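\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\C{\mathcal C}
\def\F{\mathcal F}
\def\I{\mathcal I}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\W{\mathcal W}
\def\E{\mathbb E}
\def\ca{\curvearrowright}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\title{On Group Subfactors of Profinite Crossed Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma\ca X$ be a free ergodic probability measure preserving action of an icc group. Chifan and Das asked when the inclusion $L(\Gamma)\subseteq L^\infty(X)\rtimes\Gamma$ determines the action. They expected that it does for profinite actions, and that profinite actions of property (T) groups satisfy a von Neumann algebraic strong rigidity theorem. We disprove both statements. We construct two icc property (T) groups which are not virtually isomorphic, and which have free ergodic profinite actions with isomorphic inclusions. We also construct an icc property (T) group with infinitely many free ergodic profinite actions which have isomorphic inclusions, but no two of which are virtually conjugate or orbit equivalent.
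\end{abstract}

\section{Introduction}

Let $\Gamma\ca X$ be a measure preserving action of a countable group on a probability space. Write $\I(\Gamma,X)$ for the inclusion $L(\Gamma)\subseteq L^\infty(X)\rtimes\Gamma$. The action is \emph{profinite} if it is an inverse limit of actions on finite sets. Two icc groups are \emph{virtually isomorphic} if they have isomorphic subgroups of finite index. Two ergodic actions of such groups are \emph{virtually conjugate} if they have finite index subgroups whose actions on some ergodic components are conjugate, through an isomorphism of these subgroups.

Neshveyev and St\o rmer~\cite{NS} conjectured that $\I(\Gamma,X)$ determines a weakly mixing action of an abelian group. Popa~\cite[Theorem 0.7]{Po} proved such a statement for Bernoulli actions, also of nonabelian groups, in the course of his strong rigidity theorem. Chifan and Das~\cite[Question 1.1]{CD} posed the problem for free ergodic actions of icc groups, and proved rigidity for nontrivial mixing extensions of free distal actions. They singled out two remaining cases, the mixing actions and the compact (even profinite) actions, and expected a positive answer in both.

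The profinite case is of most interest for property (T) groups. Ioana~\cite{Io} proved that their free ergodic profinite actions are determined, up to virtual conjugacy, by their orbits. Is the same true of their von Neumann algebras? That is, if free ergodic profinite actions of two icc property (T) groups have isomorphic crossed products, are they virtually conjugate? Boutonnet, Ioana and Peterson~\cite{BIP} obtained the required uniqueness of compact Cartan subalgebras for properly proximal groups. In~\cite{CD} a general strong rigidity theorem is described as very plausible, and Theorem 1.5 there is a step towards it.\\

A preliminary observation shares a point of view with Fang~\cite[Theorem 3.1]{Fa}, where unitaries normalizing an amplified inclusion are studied through the automorphisms they induce on the commutants, which fix a subalgebra pointwise. Let $\Gamma$ be icc and dense in a compact group $K$. Then the automorphisms of $L^\infty(K)\rtimes\Gamma$ fixing $L(\Gamma)$ form a copy of $K$, so the inclusion remembers $K$. If $\Gamma$ is amenable, it remembers nothing else (Proposition 2.1). For example, $2$ and $5$ are primitive roots modulo $9$, so $\mathbb Z[1/2]\rtimes 2^{\mathbb Z}$ and $\mathbb Z[1/5]\rtimes5^{\mathbb Z}$ are dense in $\mathbb Z_3\rtimes\mathbb Z_3^\times$. These nonisomorphic icc groups therefore give the same inclusion.

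This example depends on the classification of actions on the hyperfinite factor, which is not available for property (T) groups. However, a normalizer is not determined by the automorphism it induces. In section 2 we use this freedom to change the normalizers which generate $L^\infty(X)$. In section 3 we construct property (T) groups to which the change applies. Section 4 contains the two main results.
\begin{itemize}
\item There are icc property (T) groups $\Gamma,\Lambda$ which are not virtually isomorphic, and which have free ergodic profinite actions with isomorphic inclusions (Theorem 4.1).
\item There is an icc property (T) group with infinitely many free ergodic profinite actions, no two virtually conjugate, whose inclusions are all isomorphic (Theorem 4.2).
\end{itemize}

Several ingredients have precedents. Ozawa and Popa~\cite{OP} used an abelian normal subgroup to find a second Cartan subalgebra in a profinite crossed product; the group in their second decomposition is not finitely generated. Twisting an affine group by quadratic forms in characteristic two goes back to Weil~\cite{We}, and underlies the isocategorical groups of Etingof and Gelaki~\cite{EG}. Our cocycle $\vartheta$ is the classical theta characteristic cocycle followed by the Cartier operator. Quadratic constructions over $\mathbb F_2[t]$ also occur in the counterexamples to Connes' rigidity conjecture announced in 2026 by OpenAI and by S.~Zhou, which we credit from memory and do not use. In particular, we do not claim as new that different property (T) groups can have the same group factor. The point here is that the isomorphism extends to crossed products by free profinite actions.

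We do not settle the mixing case of the question of Chifan and Das. The following also remains: does profinite strong rigidity hold for property (T) groups with trivial amenable radical?

\section{On compact actions and normalizers}

\subsection{Automorphisms fixing $L(\Gamma)$}

\begin{Proposition}
Let $\Gamma$ be a countable dense icc subgroup of a compact metrizable group $K$, acting by left translation. Let $\N=L(\Gamma)$ and $\M=L^\infty(K)\rtimes\Gamma$. Then the automorphisms of $\M$ fixing $\N$ pointwise are those induced by right translations. If $\Gamma'\subseteq K'$ is another such pair and $\Gamma,\Gamma'$ are amenable, then $\I(\Gamma,K)\cong\I(\Gamma',K')$ if and only if $K\cong K'$.
\end{Proposition}

\begin{proof}
Let $V\subseteq\M$ be a finite dimensional space invariant under all $\Ad u_\gamma$, with orthonormal basis $x_i=\sum_\gamma x_{i,\gamma}u_\gamma$. The function $\gamma\mapsto\sum_i\|x_{i,\gamma}\|_2^2$ is summable and conjugation invariant. Since $\Gamma$ is icc, $V\subseteq L^\infty(K)$. In particular $\N'\cap\M=\mathbb C$. By the Peter--Weyl theorem, an automorphism fixing $\N$ preserves $L^\infty(K)$. There it commutes with left translations, so it is a right translation.

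Thus the inclusion determines $K$ as a topological subgroup of $\Aut(\M)$. The action of $K$ is faithful, and its fixed point algebra $\N$ is irreducible; that is, the action is minimal. Any two minimal actions of $K$ on the hyperfinite ${\rm II}_1$ factor are conjugate~\cite{MT}. This gives the converse for amenable groups.
\end{proof}

\subsection{Changing normalizers by a quadratic form}

From now on $k=\mathbb F_2$. Let $K$ be a compact metrizable abelian group of exponent two, and let $F$ be the group of continuous homomorphisms $K\to k$. We regard elements of $K$ as linear functions on $F$. Let $S$ be a countable group of continuous automorphisms of $K$, and $A\subseteq K$ a countable dense $S$-invariant subgroup. The element $(c,\sigma)\in K\rtimes S$ acts on $K$ by $x\mapsto\sigma x+c$, preserving Haar measure.

Restriction embeds $F$ densely in the compact group $Z={\rm Hom}(A,k)$. Let $\F$ be the space of functions $F\to k$ which extend continuously to $Z$. An element $c\in K$ belongs to $\F$ if and only if $c\in A$. For $f\in F$ and a function $q$ on $F$, put $\sigma f=f\circ\sigma^{-1}$ and $(\sigma q)(f)=q(\sigma^{-1}f)$.

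\begin{Theorem}
Suppose that $q:F\to k$ satisfies the following conditions.
\begin{enumerate}
\item There is an additive map $f\mapsto\omega_f$ from $F$ to $A$ such that $q(f+g)=q(f)+q(g)+g(\omega_f)$ for all $f,g\in F$.
\item For each $\sigma\in S$ there is $c\in K$ such that $\sigma q+q+c\in\F$.
\end{enumerate}
Let $\Gamma=A\rtimes S$ and $\Lambda=\{(c,\sigma)\in K\rtimes S:\ \sigma q+q+c\in\F\}$. Then $\Lambda$ is a group and $\I(\Gamma,K)\cong\I(\Lambda,K)$.
\end{Theorem}

\begin{proof}
For $\lambda=(c,\sigma)$ put $p_\lambda=\sigma q+q+c$. Then $p_{\lambda\lambda'}=p_\lambda+\sigma p_{\lambda'}$. So $\Lambda$ is a group, and it maps onto $S$ with kernel $A$.

We work in $\M=L^\infty(K)\rtimes\Gamma$. Identify $L(A)$ with $L^\infty(Z)$ by $u_a(z)=(-1)^{z(a)}$. The character $\chi_f=(-1)^f\in L^\infty(K)$ normalizes $L(A)$, and $\chi_f\varphi\chi_f=\varphi(\,\cdot+f)$ for $\varphi\in L^\infty(Z)$. For $\lambda=(c,\sigma)\in\Lambda$ and $f\in F$ define
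\[
w_\lambda=(-1)^{p_\lambda}\in L(A),\qquad v_\lambda=w_\lambda u_\sigma,\qquad d_f=(-1)^{q(f)}u_{\omega_f}\chi_f .
\]
Then $v$ is a unitary representation of $\Lambda$, and $v_a=u_a$ for $a\in A$. Hence $\tau(v_\lambda)=0$ for $\lambda\ne1$, and $v(\Lambda)''=L(\Gamma)$. By condition 1, $d_fd_g=d_{f+g}$.

Let $g=\sigma f$. Condition 1 gives
\[
p_\lambda(z+g)+p_\lambda(z)=p_\lambda(g)+z(\sigma\omega_f+\omega_g)
\]
for $z\in F$, and so for all $z\in Z$. Since $p_\lambda(g)=q(f)+q(g)+g(c)$,
\begin{align*}
v_\lambda d_fv_\lambda^*&=(-1)^{q(f)}u_{\sigma\omega_f}\,w_\lambda\,w_\lambda(\,\cdot+g)\,\chi_g\\
&=(-1)^{q(f)+p_\lambda(g)}u_{\omega_g}\chi_g=(-1)^{g(c)}d_g .
\end{align*}
On the other hand $\chi_f\circ\lambda^{-1}=(-1)^{g(c)}\chi_g$. Thus the $d_f,v_\lambda$ satisfy the same relations as the generators $\chi_f,u_\lambda$ of $L^\infty(K)\rtimes\Lambda$. For $f\neq0$, $\chi_f$ is orthogonal to $L(\Gamma)$, so $\tau(d_fv_\lambda)=0$. Therefore $\chi_fu_\lambda\mapsto d_fv_\lambda$ preserves the trace, and extends to a normal embedding of $L^\infty(K)\rtimes\Lambda$ into $\M$. It maps $L(\Lambda)$ onto $L(\Gamma)$. Its range then contains every $\chi_f$, so it is onto.
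\end{proof}

\section{A construction of property (T) groups}

\subsection{The groups and their actions}

Let $R=k[t]$, $\E=k(t)$ and $O=k[[t]]$. Matrix units are denoted by $e_{ij}$. With $3\times3$ blocks, put
\[
J_0=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad J=J_0+J_0^T,\qquad Sp_6(R)=\{s\in M_6(R):sJs^T=J\}.
\]
Define $\C:O\to O$ by $\C(\sum x_nt^n)=\sum x_{2n+1}t^n$. This map is additive, $\C(y^2x)=y\,\C(x)$, and its kernel consists of the squares. For $s\in Sp_6(R)$ define $\vartheta_s\in R^6$ by
\[
(\vartheta_s)_i=\C\big((Y_s)_{ii}\big),\qquad Y_s=sJ_0s^T+J_0 .
\]
The matrix $Y_s$ is symmetric and $Y_{ss'}=Y_s+sY_{s'}s^T$. Since $(sYs^T)_{ii}=\sum_js_{ij}^2Y_{jj}$ for symmetric $Y$, we get $\vartheta_{ss'}=\vartheta_s+s\vartheta_{s'}$. Also
\begin{equation}
\vartheta_{\diag(g,(g^T)^{-1})}=0,\qquad \vartheta_{1+re_{14}}=(\C(r),0,0,0,0,0).
\end{equation}

The construction depends on the following data.
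\begin{itemize}
\item[(a)] A countable $\E$-subspace $\W\subseteq k((t))^d$ containing $\E^d$. Put $\A=\W\cap O^d$.
\item[(b)] A countable property (T) group $P\subseteq GL_d(O)$ which preserves $\W$, and whose $R$-linear span $\mathcal P$ is a finitely generated $R$-module.
\item[(c)] A symmetric matrix $\Xi\in M_d(O)$ with columns in $\A$ and with diagonal $(\zeta_1^2,\dots,\zeta_d^2)$, where $\zeta\in O^d$. We require that
\[
N=\sum_{i=1}^d(\Xi\varepsilon_i\otimes\varepsilon_i+\varepsilon_i\otimes\Xi\varepsilon_i)\in\W\otimes_\E\W
\]
is $P$-invariant. Here $(\varepsilon_i)$ is the standard basis.
\end{itemize}

The $R$-module $\A$ need not be finitely generated. To compensate, we add a triangular part to the group. Choose a sequence $(a_m)_{m\geq3}$ in $\A$ which spans $\A$ over $k$ and tends to $0$ in $O^d$. For instance, list the vectors $t^j\varepsilon_i$ together with, for each $j$, the $j$-th element of $\A$ minus its Taylor polynomial of degree $j$. Define a continuous additive map $\ell:O\to O^d$ by
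\[
\ell\Big(\sum\mu_nt^n\Big)=\sum_{m\geq3}(\mu_{m!}+\mu_{2\cdot m!})\,a_m .
\]
We have $\ell(t^{m!})=a_m$. The coefficients of a rational series are eventually periodic, so for such a series the sum is finite. Hence
\begin{equation}
\ell(R)=\ell(O\cap\E)=\A .
\end{equation}
Let $\B$ be the additive span of the maps $p\ell r:O\to O^d$, where $p\in\mathcal P$ and $r\in R$ acts by multiplication. Put
\[
K_0=(O^d)^6=O^6\otimes_OO^d,\qquad K=K_0\oplus O^3,\qquad A=\A^6\oplus R^3 .
\]
Let $S$ be the group of automorphisms of $K$ of the form
\[
\sigma=\begin{pmatrix}s\otimes\pi&u\\0&g\end{pmatrix},\qquad s\in Sp_6(R),\ \pi\in P,\ g\in SL_3(R),\ u\in M_{6\times3}(\B).
\]
It preserves the dense subgroup $A$. The components $s=s(\sigma)$ and $\pi$ are determined by $\sigma$, since $R^\times=\{1\}$. Define
\[
\Gamma=A\rtimes S,\qquad \Lambda=\{(c,\sigma):\ \sigma\in S,\ c\in(\vartheta_{s(\sigma)}\otimes\zeta,\,0)+A\}.
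\]
Note that $\Gamma$ does not depend on $\Xi$.

\begin{Theorem}
$\Gamma$ and $\Lambda$ are icc groups with property (T). Their actions on $K$ are essentially free, ergodic and profinite, and $\I(\Gamma,K)\cong\I(\Lambda,K)$.
\end{Theorem}

\subsection{Four lemmas and the proof}

The first lemma collects standard facts.

\begin{Lemma}
Let $G$ have finite index in $Sp_6(R)$ or $SL_3(R)$, and let $n=6$ or $3$ accordingly.
\begin{enumerate}
\item The additive span of $G$ has finite index in $M_n(R)$. In particular, $G$ fixes no nonzero vector of $\mathcal T^n$ if $\mathcal T$ is a torsion free $R$-module, and every nonzero $G$-invariant subgroup of $R^n$ has finite index.
\item A nontrivial normal subgroup of $G$ is Zariski dense. In particular, it is not solvable, has trivial centralizer in $G$, and fixes no nonzero vector of $R^n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
There is an additive subgroup $I\subseteq R$ of finite index such that $G$ contains all root elements with parameter in $I$. Fix $0\neq r_0\in I$. For every $i$ there is $j$ such that the span contains $Ie_{ij}$ and $Ie_{ji}$, and hence $r_0Ie_{ii}$. For any $i,j$, some $g\in G$ has $g_{ij}\neq0$, so the span contains $r_0^3g_{ij}Ie_{ij}$. This proves 1.

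The group $G$ is Zariski dense, since it meets every root group in an infinite set. A normal algebraic subgroup of $Sp_6$ or $SL_3$ is the whole group or consists of scalars. As $G$ contains no nontrivial scalar, 2 follows.
\end{proof}

\begin{Lemma}
If $b=\sum_ip_i\ell t^i$ is a finite sum with $p_i\in\mathcal P$ not all zero, then $b(R)$ is infinite. Consequently $(\sigma+1)A$ is infinite for every $\sigma\in S\setminus\{1\}$.
\end{Lemma}

\begin{proof}
Suppose $p_i\neq0$. The gaps between the integers $m!$, $2\cdot m!$ tend to infinity, so $b(t^{m!-i})=p_ia_m$ for large $m$. The vectors $p_ia_m$ span the infinite space $p_i\A$ over $k$, so infinitely many of them are distinct. This also proves the second assertion when the diagonal blocks of $\sigma$ are trivial. Otherwise it follows from the $O$-linearity of those blocks.
\end{proof}

\begin{Lemma}
$\Gamma$ has property (T).
\end{Lemma}

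\begin{proof}
By (b), the ring $\mathcal R=\left(\begin{smallmatrix}R&\B\\0&R\end{smallmatrix}\right)$ is finitely generated. For every finitely generated unital ring, $EL_3(\mathcal R)$ has property (T)~\cite{EJ}, and $\mathcal R^2\subseteq\mathcal R^2\rtimes EL_2(\mathcal R)$ has relative property (T)~\cite{Ka}. So $\mathcal R^3\rtimes EL_3(\mathcal R)$ has property (T). By (2), $\A\oplus R$ is a cyclic $\mathcal R$-module. Hence
\[
\Delta=(\A^3\oplus R^3)\rtimes EL_3(\mathcal R)
\]
has property (T). Here $EL_3(\mathcal R)$ consists of all matrices $\left(\begin{smallmatrix}g_1&u\\0&g\end{smallmatrix}\right)$ with $g_1,g\in SL_3(R)$ and $u\in M_3(\B)$.

Embed $\Delta$ in $\Gamma$ using the first three coordinates of $(O^d)^6$ and the map $g_1\mapsto\diag(g_1,(g_1^T)^{-1})$. Let $\Delta'=J\Delta J$. Then $\Gamma=\Delta\Delta'\Delta\Delta'\,Sp_6(R)\,P$. The group $Sp_6(R)$ is a lattice in $Sp_6(k((t^{-1})))$, so it has property (T)~\cite[Chapter 1]{BHV}. A sufficiently almost invariant unit vector for $\Gamma$ is therefore uniformly almost invariant under each of these six subgroups, and hence under $\Gamma$. Its orbit then has a nonzero invariant vector in its closed convex hull.
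\end{proof}

\begin{Lemma}
There is a function $q:F\to k$ which satisfies condition 1 of Theorem 2.2, and for which $\sigma q+q+(\vartheta_{s(\sigma)}\otimes\zeta,0)\in\F$ for every $\sigma\in S$.
\end{Lemma}

\begin{proof}
Our function will depend only on the restriction $(f_1,\dots,f_6)$ of $f$ to $K_0=(O^d)^6$. So $\sigma$ will act on it through $s\otimes\pi$.

Let $t'$ be a second variable. Identify $x\otimes x'\in O^d\otimes_kO^d$ with $x(t)x'(t')^T\in M_d(k[[t,t']])$. Every matrix in $M_d(k[[t,t']])$ is a bilinear form on the dual of $O^d$, by extending the rule $(x\otimes x')(f,g)=f(x)g(x')$. If the form is symmetric, its value at $(f,f)$ is linear in $f$. Write $\equiv$ for equality modulo the $k[t,t']$-module $\A\otimes_k\A$. For $b\in\A\otimes_k\A$, all the functions $f\mapsto b(f_i,f_j)$ lie in $\F$.

For $r\in R$ define the symmetric form
\[
h_r=\frac{(r\Xi)(t)+(r\Xi)(t')}{t+t'}=\sum_{i,j\geq0}(r\Xi)_{i+j+1}\,t^it'^j ,
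\]
where subscripts denote Taylor coefficients. Put $h=h_1$ and
\[
q(f)=\sum_{i=1}^3h(f_i,f_{i+3}).
\]
For each $i$, the matrix $\sum_j\Xi_{i+j+1}t^j$ equals $t^{-i-1}(\Xi+\text{a polynomial matrix})$. So its columns lie in $\W\cap O^d=\A$. Each $h(f_i,\cdot\,)$ is a finite sum of such columns. This proves condition 1.

The tensor $(t+t')h=\Xi(t)+\Xi(t')$ lies in $\A\otimes_k\A$ and lifts $N$. The quotient of $\A\otimes_k\A$ by $t+t'$ is $\A\otimes_R\A$. This embeds in $\W\otimes_\E\W$, because $\A$ is flat over $R$. By (c), for $\pi\in P$,
\[
(t+t')\big(\pi(t)h\,\pi(t')^T+h\big)\in(t+t')(\A\otimes_k\A).
\]
Thus $\pi(t)h\,\pi(t')^T\equiv h$, and $\pi q+q\in\F$.

Now let $s\in Sp_6(R)$. Since $(t+t')h\equiv0$, we have $p(t,t')h\equiv p(t,t)h$ for every polynomial $p$. Moreover
\[
h_r+r(t)h=\Xi(t')\,\frac{r(t)+r(t')}{t+t'}\equiv0 .
\]
The function $sq+q$ comes from the form $(s(t)J_0s(t')^T+J_0)\otimes h$. Modulo $\F$ it is therefore
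\[
f\longmapsto\sum_{i,j}h_{(Y_s)_{ij}}(f_i,f_j).
\]
The terms with $i\neq j$ cancel in pairs, by symmetry. For the others,
\[
h_r(f_i,f_i)=f_i\big(\C(r\zeta_1^2),\dots,\C(r\zeta_d^2)\big)=f_i(\C(r)\zeta).
\]
Hence $sq+q+(\vartheta_s\otimes\zeta,0)\in\F$. Finally, $\sigma q+q=s(\pi q+q)+(sq+q)$.
\end{proof}

\begin{proof}[The proof of Theorem 3.1]
By Lemma 3.5, $\Lambda$ is the group of Theorem 2.2, and the inclusions are isomorphic. Both groups contain the dense group $A$ of translations, so both actions are ergodic. Given $n$, choose $n'\geq n$ with $\ell(t^{n'}O)\subseteq t^nO^d$. Then the open subgroup $t^nK_0\oplus t^{n'}O^3$ is $S$-invariant. So both actions are profinite.

Consider an element with linear part $\sigma\neq1$. Its fixed point set is empty or a coset of $\ker(\sigma+1)$. By Lemma 3.3, this set is null, and the element has infinitely many conjugates under $A$. A nonzero translation has no fixed point, and has infinitely many conjugates by Lemma 3.2(1). So the actions are essentially free and the groups are icc.

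An icc group has property (T) if and only if its group factor does~\cite{CJ}. Since $L(\Lambda)\cong L(\Gamma)$, Lemma 3.4 completes the proof.
\end{proof}

\section{Profinite actions with isomorphic inclusions}

\subsection{The inclusion does not determine the group}

\begin{Theorem}
There are icc property (T) groups $\Gamma,\Lambda$ which are not virtually isomorphic, and essentially free ergodic profinite actions $\Gamma\ca K$, $\Lambda\ca K$ such that $\I(\Gamma,K)\cong\I(\Lambda,K)$.
\end{Theorem}

\begin{proof}
\emph{The data.} Let $\eta\in O$ be transcendental over $\E$. Take $d=10$, and divide the coordinates into blocks of sizes $3,1,3,3$. For $y\in R^3$ and $m\in M_3(R)$, write $n=yy^T+m+m^T$ and put
\[
\Xi=\begin{pmatrix}0&0&\eta^2&\eta\\0&\eta^2&0&0\\\eta^2&0&0&0\\\eta&0&0&0\end{pmatrix},\qquad
\pi(y,m)=\begin{pmatrix}1&y&m&\eta n\\0&1&y^T&0\\0&0&1&0\\0&0&0&1\end{pmatrix}.
\]
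Thus $\zeta=(0,\eta,0,0)$, and $\pi(y,m)\pi(y',m')=\pi(y+y',m+m'+yy'^T)$. For $g\in SL_3(R)$, the matrix $\diag(g,1,(g^T)^{-1},(g^T)^{-1})$ conjugates $\pi(y,m)$ to $\pi(gy,gmg^T)$. Let $P=\{\pi(y,m)\}\rtimes SL_3(R)$ be the resulting group.

Let $\W=\E^{10}+\Xi\E^{10}$. It consists of the vectors
\begin{equation}
(x_0+\eta x_1+\eta^2x_2,\ \ \alpha+\eta^2\beta,\ \ a+\eta^2c,\ \ b+\eta c),
\end{equation}
with $\alpha,\beta\in\E$ and $x_i,a,b,c\in\E^3$. This description shows that $P$ preserves $\W$. The $R$-span of $P$ is finitely generated, since $P\subseteq M_{10}(R+R\eta)$.

The group $P$ is a lattice in the group defined by the same multiplication rules over $\mathbb K=k((t^{-1}))$. A representation of the latter with almost invariant vectors has a nonzero $SL_3(\mathbb K)$-invariant vector. If the pair $(y,m)$ has only one nonzero entry, its conjugates by the powers of a suitable diagonal matrix tend to the identity. By Mautner's lemma it fixes that vector. These elements generate the unipotent part. So the group over $\mathbb K$ has property (T), and so does $P$.

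To check (c), regard $\W\otimes_\E\W$ as a subspace of $M_{10}(\E[\eta,\eta'])$, where $\eta'$ is a second variable. Then $N=\Xi(\eta)+\Xi(\eta')=\Xi(\epsilon)$, with $\epsilon=\eta+\eta'$. Invariance under $SL_3(R)$ is clear. For $\pi=\pi(y,m)$, the only blocks in which $\pi(\eta)N\pi(\eta')^T$ could differ from $N$ are $(1,1)$, $(1,2)$ and $(2,1)$. The last two are $2\epsilon^2y$ and $2\epsilon^2y^T$, which vanish. The first is
\[
\epsilon^2(yy^T+m+m^T)+\epsilon(\eta+\eta')n=0 .
\]
Thus Theorem 3.1 applies. Suppose that $\delta:\Gamma_1\to\Lambda_1$ is an isomorphism between finite index subgroups. We derive a contradiction.\\

\emph{The semisimple quotients.} Both $\Gamma$ and $\Lambda$ map, with solvable kernel, onto
\[
Q=Sp_6(R)\times SL_3(R)\times SL_3(R).
\]
The second factor comes from $P$, and the third acts on $O^3$. Let $Q_1,Q_2$ be the images of $\Gamma_1,\Lambda_1$. By Lemma 3.2(2), they are the quotients by the largest solvable normal subgroups. So $\delta$ induces an isomorphism $\bar\delta:Q_1\to Q_2$.

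Let $C_i=Q_i\cap(SL_3(R)\times SL_3(R))$. The projections to $Sp_6(R)$ of $\bar\delta(Q_1\cap Sp_6(R))$ and of $\bar\delta(C_1)$ are commuting normal subgroups of a finite index subgroup. The first is nontrivial. Indeed, $Q_1\cap Sp_6(R)$ contains a product of nontrivial elements of the three simple root groups. This is a regular unipotent element, of order $8$, while $SL_3(R)$ has no element of order $8$. By Lemma 3.2(2), the second projection is trivial. By symmetry $\bar\delta(C_1)=C_2$. Taking centralizers, $\bar\delta(Q_1\cap Sp_6(R))=Q_2\cap Sp_6(R)$.

Let $\Sigma_1$, $P_1$, $G_1$ be the intersections of $\Gamma_1$ with the three commuting block diagonal subgroups $Sp_6(R)$, $P$, $SL_3(R)$ of $S$. Put
\[
D=\delta(\Sigma_1P_1G_1),\qquad V=\delta(P_1\cap\{\pi(y,m)\}),\qquad H=\delta(\Sigma_1).
\]
The image of $D$ has finite index in $Q$. The group $V$ is nonabelian and normal in $D$, has trivial image in $Q$, and commutes with $H$ and $\delta(G_1)$. The image of $H$ in $Q$ is a finite index subgroup of $Sp_6(R)$. Its images in $P$ and in the affine group of $K/K_0=O^3$ are therefore solvable. They have property (T), so they are finite. Shrinking $\Sigma_1$, we may assume they are trivial.\\

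\emph{The group $V$.} Each $w\in V$ has the form
\[
w(x,\mu)=\big(\pi(y_w,m_w)x+u_w\mu+c_w,\ \mu+\nu_w\big),\qquad x\in K_0,\ \mu\in O^3 .
\]
The maps $w\mapsto y_w$ and $w\mapsto\nu_w$ are homomorphisms into $R^3$. They are equivariant for $D$, acting through the second and third factors of $Q$, respectively.

Suppose all $y_w$ vanish. Then a commutator in $V$ has the form $(x,\mu)\mapsto(x+u\mu+c,\mu)$. Conjugation by an element of $H$ with component $s$ replaces $(u,c)$ by $(su,sc)$. By Lemma 3.2(1), $u=0$ and $c=0$. This is impossible, since $V$ is nonabelian. By Lemma 3.2(1) again,
\begin{equation}
\{y_w:w\in V\}\ \text{has finite index in }R^3 .
\end{equation}

The group $\delta(G_1)$ is normal in $D$, and its image in $Q$ is a nontrivial subgroup of $C_2$. Its projection to the second factor fixes every $y_w$, and so is trivial by Lemma 3.2(2). Its projection to the third factor is therefore nontrivial, and fixes every $\nu_w$. Hence $\nu_w=0$ for all $w$.\\

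\emph{The contradiction.} Now $V$ and $H$ both preserve $K_0\times\{0\}$. An element of $H$ acts there by $x\mapsto sx+c$, with $c\in\vartheta_s\otimes\zeta+\A^6$. Write $\pi_w=\pi(y_w,m_w)$. Commutation with $w$ gives
\[
(\pi_w+1)c=(s+1)c_w .
\]
The squares form an infinite subgroup of infinite index in $R$. So there are a nonzero square $r$ and a nonsquare $r'$ such that $1+re_{14}$ and $1+r'e_{14}$ come from $H$. By (1), taking the first of the six coordinates, we find $z_1,z_2\in\A$ such that for all $w\in V$,
\[
(\pi_w+1)z_1=r\,(c_w)_4,\qquad(\pi_w+1)(\C(r')\zeta+z_2)=r'(c_w)_4 .
\]
Hence $\zeta+z$ is fixed by every $\pi_w$, where $z=(z_2+r'r^{-1}z_1)/\C(r')\in\W$.

Write $z$ as in (3). The coefficient of $\eta$ in the first block of $(\pi_w+1)(\zeta+z)$ is
\[
y_w+(y_wy_w^T+m_w+m_w^T)\,b=0 .
\]
If $b=0$, then all $y_w$ vanish, contrary to (4). If $b\neq0$, multiply on the left by $b^T$ to get $b^Ty_w+(b^Ty_w)^2=0$. Then $b^Ty_w\in\{0,1\}$ for all $w$, which also contradicts (4).
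\end{proof}

\subsection{The inclusion and the group do not determine the action}

\begin{Theorem}
There is an icc property (T) group with infinitely many essentially free ergodic profinite actions, no two virtually conjugate, whose inclusions are all isomorphic.
\end{Theorem}

By~\cite[Theorem A]{Io}, a free ergodic action which is orbit equivalent to a free ergodic profinite action of an infinite property (T) group is virtually conjugate to it. This gives the following.

\begin{Corollary}
There is an icc property (T) group with infinitely many free ergodic profinite actions which are pairwise not orbit equivalent and have isomorphic crossed products.
\end{Corollary}

The proof of Theorem 4.2 uses one more lemma.

\begin{Lemma}
For $i=1,2$, let $\Sigma_i$ have finite index in $Sp_6(R)$, and let $L_i\subseteq O^6$ be a $\Sigma_i$-invariant open subgroup. Let $\Phi:L_1\to L_2$ be an isomorphism of topological groups with $\Phi\Sigma_1\Phi^{-1}=\Sigma_2$. Then $\Phi=\lambda g$ for some $\lambda\in k((t))^\times$ and $g\in GL_6(\E)$.
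\end{Lemma}

\begin{proof}
Let $\mathcal O_i$ be the additive span of $\Sigma_i$. By Lemma 3.2(1), it is a subring of finite index in $M_6(R)$, and its center $Z_i$ has finite index in $R$. Inverting the nonzero elements of $Z_i$ turns $\mathcal O_i$ into $M_6(\E)$ and $L_i$ into $k((t))^6$. So $\Ad\Phi$ extends to a ring automorphism $\rho$ of $M_6(\E)$, and $\Phi$ extends to a continuous additive bijection of $k((t))^6$ which implements $\rho$.

Since $R$ is the integral closure of each $Z_i$, we have $\rho(R)=R$, so $\rho(t)\in\{t,t+1\}$. For $0\neq z\in Z_i$, the index $[L_i:zL_i]$ is $2^{6v(z)}$, where $v$ is the $t$-adic valuation. Hence $\rho$ preserves $v$, and $\rho(t)=t$. Thus $\rho=\Ad g$ with $g\in GL_6(\E)$. The continuous map $g^{-1}\Phi$ commutes with $M_6(\E)$, so it is a scalar.
\end{proof}

\begin{proof}[The proof of Theorem 4.2]
Choose $\eta_1,\eta_2,\dots\in O$ algebraically independent over $\E$. Take $d=1$ and $P=\{1\}$, and let $\W$ be the $\E$-span of $1,\eta_1^2,\eta_2^2,\dots$. Let $\Lambda_n$ be the group obtained from $\Xi=\eta_n^2$. Since $\vartheta$ is a cocycle,
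\[
(a,\sigma)\longmapsto\big(a+(\eta_n\vartheta_{s(\sigma)},0),\ \sigma\big)
\]
is an isomorphism $\Gamma\to\Lambda_n$. By Theorem 3.1, it suffices to show that the actions of $\Lambda_m$ and $\Lambda_n$ on $K$ are virtually conjugate only if $m=n$.

Let $G_1\subseteq\Lambda_m$ and $G_2\subseteq\Lambda_n$ have finite index, with ergodic components $X_1,X_2\subseteq K$. Let $\delta:G_1\to G_2$ be an isomorphism, and $\Psi:X_1\to X_2$ an equivariant measure isomorphism. The closure of a finite index subgroup of $A$ is open. So we may take $X_i$ to be clopen, and the measurable subsets of $X_i$ with finite orbit are, modulo null sets, exactly the clopen ones. Hence we may take $\Psi$ to be a homeomorphism.

Let $W_i$ be the kernel of $G_i\to Q=Sp_6(R)\times SL_3(R)$. It is the largest solvable normal subgroup of $G_i$, so $\delta(W_1)=W_2$. It has finite index in the group of maps
\[
(x,\mu)\mapsto(x+u\mu+a,\ \mu+\nu),\qquad u\in M_{6\times3}(\B),\ a\in\A^6,\ \nu\in R^3 .
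\]
The commutator of two such maps is the translation by $u\nu'+u'\nu$. By Lemma 3.3, $uR^3$ is infinite if $u\neq0$, and $M_{6\times3}(\B)\nu$ is infinite if $\nu\neq0$. So the center of $W_i$ is $B_i=G_i\cap\A^6$, and $\delta(B_1)=B_2$.

Let $L_i\subseteq O^6$ be the closure of $B_i$. Choose $x=(\kappa,\mu)\in X_1$ with $\mu\in R^3$, and write $\Psi(x)=(\kappa',\mu')$. The formula $\Phi(a)=\Psi(x+a)+\Psi(x)$ extends $\delta|_{B_1}$ to a topological isomorphism $L_1\to L_2$. It satisfies $\Phi s(\gamma)=s(\delta\gamma)\Phi$ for $\gamma\in G_1$. By Lemma 4.4, $\Phi=\lambda g$. The $\E$-span of $B_i$ is $\W^6$, so $\lambda\W=\W$. Then $\lambda,\lambda^2\in\W$, and algebraic independence forces $\lambda\in\E$. Thus $\Phi\in GL_6(\E)$.

Let $H\subseteq G_1$ be the stabilizer of the set $x+L_1$. The stabilizer in $\Lambda_m$ of $O^6\times\{\mu\}$ maps onto $Q$. It permutes the finitely many cosets of $t^jO^6$, and $t^jO^6\subseteq L_1$ for large $j$. So the image of $H$ in $Q$ has finite index. Since $\delta(W_1)=W_2$, the same holds for $\delta(H)$. For $\gamma\in H$,
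\begin{equation}
\delta(\gamma)\Psi(x)+\Psi(x)=\Phi(\gamma x+x)\in O^6\oplus0 .
\end{equation}
The second component of (5) shows that $(g'+1)\mu'\in R^3$ for all $g'$ in a finite index subgroup of $SL_3(R)$. So $\mu'\in(O\cap\E)^3$. By (2), $u\mu$ and $u\mu'$ lie in $\A^6$ for all $u\in M_{6\times3}(\B)$.

Put $\W_n=\W+\E\eta_n$ and $s=s(\gamma)$. Modulo $\W_n^6$, the first component of (5) now reads
\[
(\Phi s\Phi^{-1}+1)\kappa'=\Phi\big((s+1)\kappa+\eta_m\vartheta_s\big).
\]
With $z=\kappa+\Phi^{-1}\kappa'$, this says that
\[
\eta_m\vartheta_s+(s+1)z\in\W_n^6
\]
for all $s$ in a finite index subgroup of $Sp_6(R)$. First take $s=\diag(1+re_{ij},1+re_{ji})$, with $i\neq j$ and $r\neq0$. By (1), we obtain $z\in\W_n^6$. Then take $s=1+re_{14}$, with $r$ not a square. By (1), $\C(r)\eta_m\in\W_n$, so $\eta_m\in\W_n$. Hence $m=n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.
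\bibitem{BIP} R. Boutonnet, A. Ioana and J. Peterson, Properly proximal groups and their von Neumann algebras, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
\bibitem{CD} I. Chifan and S. Das, Rigidity results for von Neumann algebras arising from mixing extensions of profinite actions of groups on probability spaces, arXiv:1903.07143.
\bibitem{CJ} A. Connes and V. Jones, Property T for von Neumann algebras, Bull. London Math. Soc. 17 (1985).
\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, Invent. Math. 179 (2010).
\bibitem{EG} P. Etingof and S. Gelaki, Isocategorical groups, Internat. Math. Res. Notices (2001).
\bibitem{Fa} J. Fang, On completely singular von Neumann subalgebras, arXiv:math/0606649.
\bibitem{Io} A. Ioana, Cocycle superrigidity for profinite actions of property (T) groups, Duke Math. J. 157 (2011).
\bibitem{Ka} M. Kassabov, Universal lattices and unbounded rank expanders, Invent. Math. 170 (2007).
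\bibitem{MT} T. Masuda and R. Tomatsu, Classification of minimal actions of a compact Kac algebra with amenable dual, Comm. Math. Phys. 274 (2007).
\bibitem{NS} S. Neshveyev and E. St\o rmer, Ergodic theory and maximal abelian subalgebras of the hyperfinite factor, J. Funct. Anal. 195 (2002).
\bibitem{OP} N. Ozawa and S. Popa, On a class of ${\rm II}_1$ factors with at most one Cartan subalgebra, II, Amer. J. Math. 132 (2010).
\bibitem{Po} S. Popa, Strong rigidity of ${\rm II}_1$ factors arising from malleable actions of $w$-rigid groups, II, Invent. Math. 165 (2006).
\bibitem{We} A. Weil, Sur certains groupes d'op\'erateurs unitaires, Acta Math. 111 (1964).
\end{thebibliography}
\end{document}
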